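\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{tw}{Theorem}[section]
\newtheorem{prop}[tw]{Proposition}
\newtheorem{lem}[tw]{Lemma}
\newtheorem{wn}[tw]{Corollary}
\theoremstyle{remark}
\newtheorem{uw}[tw]{Remark}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\fal}[1]{\widetilde{#1}}
\DeclareMathOperator{\tws}{tw}
\numberwithin{equation}{section}

\begin{document}

\title[Stretch factors on surfaces]{Stretch factors on orientable and nonorientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be the identity or a pseudo-Anosov homeomorphism of a surface, orientable or not. We determine the stretch factors of all pseudo-Anosov maps which become isotopic to $f$ when some punctures are forgotten. Above the stretch factor of $f$, the only restriction is the classical one on Galois conjugates. As an application we show that a number $\lambda>1$ is a stretch factor on a nonorientable surface if and only if it is an algebraic unit whose other conjugates satisfy $1/\lambda<|z|<\lambda$, and that it then occurs on all but finitely many nonorientable surfaces. The analogous statement holds for orientable surfaces, and in particular for braids.
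\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a closed connected surface, not necessarily orientable, and let $P\subset S$ be a finite set of punctures. We write $N_g^s$ and $S_g^s$ for the nonorientable and the orientable surface of genus $g$ with $s$ punctures. A pseudo-Anosov homeomorphism $f$ of $(S,P)$ preserves $P$, may have one-pronged singularities only in $P$, and may reverse orientation. Its stretch factor is denoted by $\lambda(f)$, and we put $\lambda(\mathrm{id})=1$.

An algebraic unit $\lambda>1$ will be called \emph{admissible} for $f$ if its Galois conjugates other than $\lambda$ lie in the annulus
\[\mathbb{A}_\lambda=\{z\in\mathbb{C}:1/\lambda<|z|<\lambda\}.\]
One exception is allowed when $S$ is orientable, namely the conjugate $\varepsilon/\lambda$, where $\varepsilon=1$ if $f$ preserves orientation and $\varepsilon=-1$ otherwise.

\subsection{Background}
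Stukow \cite{Stu} computed the intersection number $I(t_a^n(b),b)$ for a Dehn twist $t_a$ on a nonorientable surface. One of his motivations was Thurston's theory of surface homeomorphisms \cite{Thu}, in which the growth of intersection numbers under iteration is measured by the stretch factor. A basic question of this theory is which numbers are stretch factors \cite[Question 10.2]{Mar}.

Fried \cite{Fri} found the restriction on conjugates described above; units satisfying it are known as bi-Perron units. He asked whether each of them has a power which is a stretch factor on some surface. Pankau \cite{Pan} proved this for Salem numbers, and Liechti and Pankau \cite{LP} for units with real or unimodular conjugates. The recent survey \cite{RZ} lists the realisation problem as open. Analogous problems have been solved for nonnegative matrices \cite{Lin}, for interval maps \cite{Thu2} and for end-periodic maps \cite{HLW}.

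On a prescribed surface, Strenner \cite{Str} determined the possible algebraic degrees of stretch factors in almost all cases. Liechti and Strenner \cite{LS} showed that stretch factors on nonorientable surfaces have no conjugates on the unit circle.

\subsection{Main results}
We solve the realisation problem with both the underlying closed surface and the isotopy class prescribed, and without passing to powers. Let $f$ be the identity or a pseudo-Anosov map of $(S,P)$, and let $\lambda>\lambda(f)$. We prove that \emph{there is a pseudo-Anosov map of some $(S,Q)$, $Q\supseteq P$, which is isotopic to $f$ relative to $P$ and has stretch factor $\lambda$, if and only if $\lambda$ is admissible for $f$} (cf Theorem \ref{tw:main}). The case of the identity gives the complete list of stretch factors of braids on any closed surface. In particular it answers Fried's question.

We then show that \emph{a number is a stretch factor either on no surface $N_g^s$ or on all but finitely many of them, and the second case occurs exactly for admissible units}. The same holds for orientation preserving maps of the surfaces $S_g^s$ (cf Theorem \ref{tw:all}).

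The proof inserts discs along two long periodic orbits of $f$ and composes the resulting map with twists. Section \ref{sec:action} gives an exact formula for the growth of intersection numbers under such a composition. Section \ref{sec:small} reduces the case of the identity to the pseudo-Anosov case. Section \ref{sec:eq} solves the equation which says that the growth rate is $\lambda$, and Section \ref{sec:main} realises the solution by arcs in a disc.

Several ideas come from earlier work. The positivity in Section \ref{sec:action} is modelled on Penner's construction \cite{Pen}, and our proofs of irreducibility adapt an argument of Fathi \cite{Fat}. Twists composed with a rotation were used in \cite{LS}. Finding lattice points deep inside a cone is the method of Lind \cite{Lin}.

\section{Preliminaries}
Let $F=S\setminus P$ have negative Euler characteristic. A \emph{circle} is a simple closed curve on $F$. As in \cite{Stu}, it is \emph{generic} if it bounds neither a disc with fewer than two punctures nor an unpunctured M\"obius strip. A \emph{multicurve} is a nonempty union of disjoint, pairwise nonisotopic generic circles. Invariance and disjointness of multicurves are understood up to isotopy, and $I$ is the geometric intersection number.

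We use the following standard facts \cite{FLP,Thu,Wu}. A mapping class without invariant multicurves is periodic or pseudo-Anosov. A pseudo-Anosov class $\varphi$ preserves no multicurve and no system of essential arcs, and $I(\varphi^t a,b)^{1/t}\to\lambda(\varphi)$ for generic circles $a,b$. It has a Markov partition with a primitive transition matrix, so the number of its orbits of least period $m$ tends to infinity with $m$.

\begin{prop}[cf \cite{Fri,LS}]\label{prop:nec}
The stretch factor $\lambda$ of a pseudo-Anosov map $\varphi$ is admissible for $\varphi$.
\end{prop}
\begin{proof}
Let $S$ be orientable. After passing to a branched double cover we may assume that the foliations are given by closed forms $dx,dy$. One of the two automorphisms $\pm\varphi^*$ of $H^1(S;\zz)$ multiplies $[dx]$ by $\lambda$ and $[dy]$ by $\varepsilon/\lambda$. By \cite[Theorem 5.3]{McM}, applied to $\varphi^{\pm2}$, these eigenvalues are simple and all the others lie in $\mathbb{A}_\lambda$.

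If $S$ is nonorientable, then $\varphi$ has lifts to the orientation cover with both values of $\varepsilon$. Hence neither of $\pm1/\lambda$ is a conjugate of $\lambda$.
\end{proof}

Let $t_c$ be a Dehn twist about a two-sided circle $c$. Counting the crossings of the obvious representative of $t_c^na$ gives
\begin{equation}\label{eq:tri}
I(t_c^na,b)\le I(a,b)+|n|\,I(a,c)\,I(c,b).
\end{equation}

Suppose that $c$ is generic. Choose a hyperbolic metric in which $c$ has a fixed small length, and let $U$ be the standard collar of $c$. For a geodesic multicurve $x$ crossing $c$, let $\tws(x)\in\rr$ be the signed number of turns which a chosen component of $x\cap U$ makes round $U$. The sign is chosen so that $t_c$ adds a turn.

\begin{lem}\label{lem:tw}
There is a universal integer $C\ge3$ such that, for multicurves $x,y$ crossing $c$:
\begin{enumerate}
\item $I(x,y)\ge(|\tws(x)-\tws(y)|-C)\,I(x,c)\,I(y,c)$;
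\item $|\tws(t_c^nx)-\tws(x)-n|\le C$ for every $n\in\zz$;
\item if $|\tws(x)-\tws(y)|\le3C$ and $n\ge10C$, then $I(x,y)\le I(t_c^{-n}x,y)$.
\end{enumerate}
\end{lem}
\begin{proof}
Two tight arcs across $U$ whose numbers of turns differ by $\tau$ meet between $|\tau|-1$ and $|\tau|+1$ times. In particular the numbers of turns of disjoint arcs differ by at most $1$. This gives (1).

Statement (2) is the standard property of twisting numbers, see \cite[\S3]{Min} and \cite[\S2.4]{MM}. Its proof takes place in the annular cover and does not use orientability.

For (3), let $x'$ be the geodesic representative of $t_c^{-n}x$. By (2), $|\tws(x')+n-\tws(y)|\le4C$. So each arc of $x'\cap U$ meets each arc of $y\cap U$ at least $n-4C-3\ge5C$ times. Twist $x'$ inside $U$ by $t_c^n$ and pull its arcs tight. We get a representative of $x$ which agrees with $x'$ outside $U$, and each pair of arcs now meets at most $4C+3\le5C$ times.
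\end{proof}

From now on we fix $n=10C$.

\section{Action of twists on a coherent family of circles}\label{sec:action}
\subsection{Definitions}
A \emph{framed circle} is a generic two-sided circle with an orientation and a coorientation. Let $\gen{a,b}$ be the signed number of times that the oriented circle $b$ crosses the cooriented circle $a$. This is the value of a cohomology class on a homology class, and $|\gen{a,b}|\le I(a,b)$. If $c$ is framed, we let $t_c$ be the twist for which
\begin{equation}\label{eq:hom}
\gen{t_ca,b}=\gen{a,b}+\gen{a,c}\gen{c,b}.
\end{equation}

Let $\psi$ be a homeomorphism of $F$ and let $\cC$ be a finite family of disjoint framed circles. Put
\[T=\prod_{c\in\cC}t_c^n,\qquad\varphi=T\psi,\qquad G(z)=\Big(\sum_{j\ge1}I(\psi^ja,b)\,z^j\Big)_{a,b\in\cC}.\]
We call $\cC$ \emph{coherent} if $\gen{\psi^ja,b}=I(\psi^ja,b)$ for all $a,b\in\cC$ and $j\ge1$.

\subsection{The formula}
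\begin{tw}\label{tw:formula}
For $a,b\in\cC$ we have, coefficient by coefficient,
\[\sum_{t\ge1}I(\varphi^ta,b)\,z^t\le\sum_{k\ge0}n^k\big(G(z)^{k+1}\big)_{ab}.\]
If $\cC$ is coherent, then equality holds.
\end{tw}
\begin{proof}
The map $T_j=\psi^jT\psi^{-j}$ is a product of twists about the circles of $\psi^j\cC$, and $\varphi^t=T_0T_1\cdots T_{t-1}\psi^t$. A \emph{chain} is a sequence $(j_0,c_0),\dots,(j_{k+1},c_{k+1})$ with
\[t=j_0>j_1>\dots>j_{k+1}=0,\qquad c_i\in\cC,\quad c_0=a,\quad c_{k+1}=b.\]
Its \emph{weight} is $n^k\prod_{i=0}^kI(\psi^{j_i}c_i,\psi^{j_{i+1}}c_{i+1})$. The coefficient of $z^t$ on the right hand side is the total weight of all chains.

Applying \eqref{eq:tri} to $T_0,T_1,\dots$ in turn shows that $I(\varphi^ta,b)$ is at most this total weight. Applying \eqref{eq:hom} in the same way expresses $\gen{\varphi^ta,b}$ as the same sum with $\gen{\cdot,\cdot}$ in place of $I$. For a coherent family the two sums agree, and $\gen{\varphi^ta,b}\le I(\varphi^ta,b)$.
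\end{proof}

\begin{prop}\label{prop:coh}
Let $\cC$ be coherent and $\lambda>1$. Suppose that the matrix $nG(1/\lambda)$ is finite, irreducible, and fixes a positive vector. Then
\[\limsup_{t\to\infty}I(\varphi^ta,b)^{1/t}=\lambda\quad\text{for all }a,b\in\cC,\]
and every $\varphi$-invariant multicurve is disjoint from $\cC$.
\end{prop}
\begin{proof}
By the Perron--Frobenius theorem the series of Theorem \ref{tw:formula} diverges at $z=1/\lambda$. It converges for $0<z<1/\lambda$, because then $G(z)\le z\lambda\,G(1/\lambda)$. This proves the first claim.

Suppose that $\varphi\gamma=\gamma$ and $I(\gamma,c)>0$ for some $c\in\cC$. Choose $t\ge1$ with $I(\varphi^tc,c)>0$, and put $x=\varphi^tc$, $y=\varphi^{-t}c$. Both circles cross $c$, and $I(\gamma,x)=I(\gamma,y)=I(\gamma,c)$. By Lemma \ref{lem:tw}(1), $\tws(x)$ and $\tws(y)$ are within $C+1$ of $\tws(\gamma)$. Lemma \ref{lem:tw}(3) now gives
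\[I(\varphi^{2t}c,c)=I(x,y)\le I(t_c^{-n}x,y)=I(\varphi^tt_c^{-n}\varphi^tc,c).\]
The map $\varphi^tt_c^{-n}\varphi^t$ is obtained from $T_0\cdots T_{2t-1}\psi^{2t}$ by deleting the twists about $\psi^tc$ from $T_t$. So the right hand side is at most the total weight of the chains which avoid $(t,c)$. The left hand side is the total weight of all chains. This is a contradiction, since the chains through $(t,c)$ have total weight $nI(\varphi^tc,c)^2>0$.
\end{proof}

\section{Surface braids with small stretch factors}\label{sec:small}
For pseudo-Anosov maps with small stretch factor on orientable surfaces of fixed genus see \cite{Tsa}. We need examples which are isotopic to the identity, also in the nonorientable case.

\begin{prop}\label{prop:small}
For every $(S,P)$ and $\lambda>1$ there are a finite set $Q\supseteq P$ and a pseudo-Anosov map of $(S,Q)$ which is isotopic to the identity relative to $P$ and has stretch factor less than $\lambda$.
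\end{prop}
\begin{proof}
An orientable $S$ is the orientation cover of a nonorientable surface, and both the map and the isotopy can be lifted. So let $S$ be nonorientable. We may also enlarge $P$, so let $|P|\ge3$.

Represent $S$ as a sphere with crosscaps placed along a meridian. Choose parallels so that the two polar caps contain no crosscaps and no points of $P$, and each zone between consecutive parallels contains either one crosscap or one point of $P$, and nothing else. Let $\alpha$ be the arc of the meridian from the first parallel to the last. It misses $P$, and it meets each parallel and the core of each crosscap once.

Thicken the parallels and the cores to disjoint annuli and M\"obius strips, which we call \emph{belts}. Each belt is the quotient of $\rr\times[-1,1]$ by $(u,v)\mapsto(u+1,\pm v)$, and we may assume that $\alpha$ meets it in $\{u=0\}$. Define a flow by
\[\Theta_t(u,v)=(u+t(1-|v|),v)\]
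on the belts and by the identity elsewhere. Choose the direction of $u$ in each belt so that $\alpha$ is always pushed to the same side of itself.

Let $\psi=\Theta_{1/k}$, where $k$ is large. Let $Q$ consist of $P$ and one $\psi$-orbit of $k$ points on the core of each belt. On the first and last parallels take the orbits of the ends of $\alpha$, and on the other cores take orbits missing $\alpha$. Let $c$ be the boundary of a thin neighbourhood of $\alpha$, and put $\varphi=t_c^n\psi$. This map is isotopic to the identity relative to $P$.

For $0<t<1$ the arc $\Theta_t\alpha$ can be pushed off $\alpha$. In general it winds at most $t$ times round each belt. Hence $I(\psi^jc,c)=0$ for $0<j<k$, and $I(\psi^jc,c)\le C_1j$ for all $j\geq 1$, with $C_1$ independent of $k$. Fix $z\in(1/\lambda,1)$. For large $k$ we have $nG(z)<1$, so by Theorem \ref{tw:formula} the growth rate of $I(\varphi^tc,c)$ is at most $1/z<\lambda$. It remains to prove that $\varphi$ is pseudo-Anosov.

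The map $\psi^{2k}$ is a product of nonzero powers of twists about the generic boundary circles of the belts, and these circles are pairwise nonisotopic. So every $\psi^{2k}$-invariant multicurve is disjoint from them. In particular $\psi^kc\not\simeq c$. As these two circles bound discs with the same two punctures, $I(\psi^kc,c)>0$. Moreover,
\[\varphi^kc=t_c^n\psi^kc,\qquad\varphi^{-k}c=\psi^{-k}c.\]

Let $\gamma$ be a $\varphi$-invariant multicurve, and suppose that it crosses $c$. Since $I(\gamma,\varphi^{\pm k}c)=I(\gamma,c)$, Lemma \ref{lem:tw}(1) gives
\[|\tws(t_c^n\psi^kc)-\tws(\psi^{-k}c)|\le2C+2.\]
A boundary circle of a belt separating the ends of $\alpha$ is $\psi$-invariant and crosses $c$. So the same argument gives $|\tws(\psi^kc)-\tws(\psi^{-k}c)|\le2C+2$. By Lemma \ref{lem:tw}(2), $n\le5C+4$, which is false.

Thus $\gamma$ is disjoint from $c$. It is then $\psi$-invariant, so it is disjoint from all the arcs $\psi^j\alpha$ and from the boundaries of the belts. Apart from the polar caps, the regions between the belts are pairs of pants, so every component of $\gamma$ can be isotoped into a belt. But the arcs $\psi^j\alpha$ cut each belt, with the adjacent polar cap if there is one, into discs with at most one puncture. Hence there is no such $\gamma$.

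Finally, a periodic homeomorphism which is isotopic to the identity on the hyperbolic surface $S\setminus P$ is the identity. Since $\varphi$ moves points of $Q$, its class is not periodic.
\end{proof}

\section{An equation in a number field}\label{sec:eq}
A vector or matrix is called positive if all its entries are positive.

\begin{lem}\label{lem:eq}
Let $\Lambda>1$ be an algebraic unit whose conjugates other than $\Lambda^{\pm1}$ lie in $\mathbb{A}_\Lambda$, and let $\nu$ be a positive integer. Let $D$ be a square matrix of size at least $2$ over $\qq(\Lambda)\subset\rr$ such that:
\begin{enumerate}
\item[(a)] $D$ is invertible, and $Dv_0$ is positive for some positive vector $v_0$;
\item[(b)] if $1/\Lambda$ is a conjugate of $\Lambda$, then the automorphism $\Lambda\mapsto1/\Lambda$ takes $D$ to $D^{T}$;
\item[(c)] if $\sigma$ is an embedding with $|\sigma(\Lambda)|=1$, then $\sigma(D)$ has a negative diagonal entry.
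\end{enumerate}
Then there is an integer $L$ with the following property. For arbitrarily large $K$ there are positive vectors $v,w$ and a Laurent polynomial $\Phi(X)=\sum_{|l|\le L}\Phi_lX^l$ such that
\begin{equation}\label{eq:sys}
\Phi(\Lambda)w=\kappa Dv,\qquad\Phi(\Lambda^{-1})^Tv=\kappa w/\nu,\qquad\kappa=\Lambda^K-\Lambda^{-K},
\end{equation}
where the $\Phi_l$ are matrices with three columns whose entries are positive multiples of $4$.
\end{lem}
\begin{proof}
Let $\pi$ be the least common multiple of the minimal polynomials of $\Lambda$ and $1/\Lambda$. Put $\cO=\zz[X]/(\pi)$, $R=\cO\otimes\qq$ and $R_\rr=\cO\otimes\rr$. We regard elements of $R_\rr$ as functions on the roots $\mu$ of $\pi$ which commute with complex conjugation. The element $X$ is a unit of $\cO$, and $X\mapsto X^{-1}$ defines an involution $x^*(\mu)=x(1/\mu)$. On matrices, $*$ also includes transposition.

The ring $R$ is $\qq(\Lambda)$ or $\qq(\Lambda)\times\qq(\Lambda)$, and its fixed subring $R_0$ is a number field. In the second case replace $D$ by $(D,D^T)$. Then $D^*=D$ in both cases. Consider the nondegenerate quadratic form over $R_0$
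\[H(v,w)=v^*Dv+w^*w/\nu,\]
where $v$ and $w$ are vectors over $R$ and $w$ has three entries. For $e\in R_\rr$ with $e^*=-e$, consider the system
\begin{equation}\label{eq:e}
\Phi w=eDv,\qquad\Phi^*v=ew/\nu.
\end{equation}
Let $e_\infty$ take the values $\pm1$ at $\Lambda^{\pm1}$ and $0$ at the other roots. By the assumption on conjugates,
\begin{equation}\label{eq:lim}
\Lambda^{-K}(X^K-X^{-K})\to e_\infty\quad\text{in }R_\rr.
\end{equation}

\emph{Step 1: a real solution for $e=e_\infty$.} Let $\pi_1=\prod(X-\mu)$, the product being over the roots which are not positive reals. This real polynomial is palindromic, has even degree, and is positive on $[0,\infty)$. By P\'olya's theorem, $(1+X)^{2j}\pi_1$ has positive coefficients for all large $j$. Dividing by a monomial, we get a Laurent polynomial $b(X)=b(X^{-1})$ which has positive coefficients in all degrees $|l|\le L$, vanishes at the roots of $\pi_1$, and satisfies $b(\Lambda)=1$. We take $j$ so large that the $X^l$ with $|l|\le L$ span $R$.

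In this step $D(\Lambda)$ is the original real matrix. Choose a positive $w_0\in\rr^3$ with $|w_0|^2=\nu\,v_0^TD(\Lambda)v_0$, and put
\[u_0=D(\Lambda)v_0,\qquad M=u_0w_0^T/|w_0|^2,\qquad\Phi^\circ=b(X)M.\]
All coefficients of $\Phi^\circ$ are positive. We define $v,w$ over $R_\rr$ by their values at the roots.
\begin{itemize}
\item Put $v(\Lambda)=v_0$, $w(\Lambda)=w_0$ and $w(1/\Lambda)=-w_0$, and define $v(1/\Lambda)$ by $D(\Lambda)^Tv(1/\Lambda)=u_0$. Then $u_0^Tv(1/\Lambda)=u_0^Tv_0=|w_0|^2/\nu$. It follows that \eqref{eq:e} holds for $\Phi^\circ$ at $\Lambda^{\pm1}$, and that $H(v,w)$ vanishes there.
\item Consider another pair $\mu^{\pm1}$ with $|\mu|\ne1$. Choose nonzero real vectors $v(\mu)$, $v(1/\mu)$ orthogonal to $u_0$, and $w(\mu)$ orthogonal to $w_0$. As $w_0^\perp$ has dimension $2$, there is a nonzero $w(1/\mu)$ orthogonal to $w_0$, real if $\mu$ is real, for which $H(v,w)$ vanishes at $\mu$. Both sides of \eqref{eq:e} are then zero at $\mu^{\pm1}$. For nonreal $\mu$, the values at $\bar\mu^{\pm1}$ are the complex conjugates.
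\item If $|\mu|=1$, then by (c) there is a basis vector $v(\mu)$ with $v^*Dv$ negative at $\mu$. Choose a real $w(\mu)\ne0$ such that $H(v,w)$ vanishes at $\mu$. Both sides of \eqref{eq:e} are zero, since $b(\mu)=0$.
\end{itemize}
Thus $H(v,w)=0$, and neither $v$ nor $w$ vanishes at any root.

\emph{Step 2: rational $v$ and $w$.} Suppose that $v,w$ vanish at no root, and choose $v',w'$ with $v'^*v=w'^*w=1$. The map $\Phi\mapsto(\Phi w,\Phi^*v)$ takes values in $\{(x,y):v^*x=y^*w\}$. On this set it has the right inverse
\begin{equation}\label{eq:inv}
(x,y)\mapsto xw'^*+v'y^*-v'(v^*x)w'^*.
\end{equation}
If $H(v,w)=0$ and $e^*=-e$, then $(eDv,ew/\nu)$ belongs to this set. We lift matrices over $R_\rr$ to Laurent polynomials of degree at most $L$ by a fixed rational linear section.

The form $H$ has more than four variables over $R_0$, and by Step 1 it is isotropic at every archimedean place. By the Hasse--Minkowski theorem it is isotropic over $R_0$. A smooth quadric with a rational point satisfies weak approximation. So we can replace $(v,w)$ by an arbitrarily close isotropic vector over $R$.

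The error of $\Phi^\circ$ in \eqref{eq:e} is then small, and \eqref{eq:inv} corrects it by a small change of coefficients. We obtain $v,w$ over $R$, vanishing at no root and positive at $\Lambda$, and a real solution $\Phi^1$ of \eqref{eq:e} for $e=e_\infty$ with positive coefficients. These are fixed from now on.

\emph{Step 3: integral $\Phi$.} By \eqref{eq:inv}, the system \eqref{eq:e} has a rational solution for each $e$ in a basis of the lattice $\cO^-=\{e\in\cO:e^*=-e\}$. So there is an integer $N\geq 1$ such that for every $e\in N\cO^-$ it has a solution with coefficients in $4\zz$. Let $K$ be a multiple of the order of $X$ in $(\cO/N\cO)^\times$. Then $e=X^K-X^{-K}$ lies in $N\cO^-$.

The real solutions for this $e$ form an affine space parallel to a rational subspace which does not depend on $K$. Hence each of them is within a bounded distance of a solution with coefficients in $4\zz$. By \eqref{eq:lim} and \eqref{eq:inv}, there are real solutions of the form $\Lambda^K(\Phi^1+o(1))$. For large $K$ the nearby solutions over $4\zz$ have positive coefficients. Evaluation at $\Lambda$ gives \eqref{eq:sys}.
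\end{proof}

\section{Stretch factors in a given isotopy class}\label{sec:main}
\begin{tw}\label{tw:main}
Let $f$ be the identity or a pseudo-Anosov homeomorphism of $(S,P)$, and let $\lambda>\lambda(f)$. The following conditions are equivalent:
\begin{enumerate}
\item for some finite $Q\supseteq P$ there is a pseudo-Anosov homeomorphism of $(S,Q)$ which is isotopic to $f$ relative to $P$ and has stretch factor $\lambda$;
\item $\lambda$ is an algebraic unit admissible for $f$.
\end{enumerate}
\end{tw}

Proposition \ref{prop:nec} shows that (1) implies (2). For the converse we may assume, by Proposition \ref{prop:small}, that $f$ is pseudo-Anosov with $\lambda_0=\lambda(f)<\lambda$. We may also assume that $P$ contains all the singularities. Then $S\setminus P$ has flat charts $(x,y)$, unique up to translation and signs, in which the linear part of $f$ is $(\pm\lambda_0x,\pm\lambda_0^{-1}y)$. Let $d$ be the degree of $\lambda$, and put $\nu=2n$.

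\subsection{Two periodic orbits}
Call a periodic point outside $P$ \emph{straight} if the derivative of its first return map has positive diagonal entries. Straight points are dense. Indeed, let $\omega,\omega'$ be closed paths at one vertex of the transition graph of a Markov partition which are not powers of a common path. The signs of the derivative are multiplicative along paths, so they are trivial along $\omega^{2i}\omega'^2$. For large $i$ this path is not a proper power, and $\omega$ may contain any given path. All but finitely many periodic orbits have a unique code, so the claim follows.

Choose a straight point $p_1$ whose period $m$ is so large that $\Lambda=\lambda^m$ satisfies
\begin{equation}\label{eq:s1}
7(d+1)\sum_{l\ge1}l\Lambda^{-l}<\frac1{3\nu}.
\end{equation}
No other conjugate of $\lambda$ has modulus $\lambda$, so $\qq(\Lambda)=\qq(\lambda)$. If $S$ is orientable, then $\varepsilon^m=1$. Hence the conjugates of $\Lambda$ other than $\Lambda^{\pm1}$ lie in $\mathbb{A}_\Lambda$. Moreover, $1/\Lambda$ is a conjugate of $\Lambda$ only if $S$ is orientable and $\varepsilon/\lambda$ is a conjugate of $\lambda$.

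For $k\ge2$ put
\[\Gamma_k(Z)=\frac{Z+Z^k}{(1-Z)(1-Z^k)},\quad\text{so that}\quad\Gamma_k(e^{it})=-\tfrac12\Big(1+\cot\tfrac t2\cot\tfrac{kt}2\Big).\]
If $e^{it}$ is not a root of unity, these values are unbounded above as $k$ varies. So we can choose $k_1,\dots,k_d\ge2$ such that
\begin{equation}\label{eq:circ}
\max_i\Gamma_{k_i}(1/\mu)>1\quad\text{for every conjugate $\mu$ of $\Lambda$ with }|\mu|=1.
\end{equation}

Take another straight orbit passing very close to $p_1$. Let $m_2$ be its period, $p_2$ its point nearest to $p_1$, and $\alpha$ the segment $[p_1,p_2]$. The interior of $\alpha$ misses $P$ and both orbits. The segment is neither horizontal nor vertical, since the two orbits are not asymptotic.

Let $n_j$ be the number of interior points of $\alpha$ lying on $f^j\alpha$. Fix a Euclidean disc of radius $\delta$ about $p_1$, and assume $|\alpha|\le\delta/2$. Each passage of $f^j\alpha$ through this disc meets $\alpha$ at most once. Apart from the first and last, the passages which meet $\alpha$ have length at least $\delta$. Hence $n_j\le3\lambda_0^j$.

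Given $J$, we have $n_j=0$ for $1\le j\le J$ if $\alpha$ is short enough. Indeed, either $f^j\alpha$ is near $f^jp_1\ne p_1$, or it is a short segment leaving $p_1$ in another direction. Also $m_2\to\infty$ as $p_2\to p_1$. Since $\lambda_0<\lambda$, we can choose $p_2$ so that
\begin{equation}\label{eq:s2}
2\sum_{j\ge1}n_j\lambda^{-j}<\frac1{3\nu},\qquad7\sum_{l\ge1}l\lambda^{-lm_2}<\frac1{3\nu}.
\end{equation}

\subsection{Construction}
The construction depends on a Laurent polynomial $\Phi=\sum_{|l|\le L}\Phi_lX^l$ and an integer $K>\max(L,k_1,\dots,k_d)$. The $\Phi_l$ are matrices with rows $0,\dots,d$ and columns $1,2,3$, whose entries are positive multiples of $4$. These data will be chosen at the end. Put $q=2K$ and $\eta=1/((d+1)q)$.

\subsubsection*{The map $\psi$}
Replace each point of the two orbits by its circle of directions, and glue in a disc. We identify the resulting surface with $S$. Let $\Delta_1,\Delta_2$ be the discs at $p_1,p_2$.

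A choice of the sign of $dy$ orients $\alpha$ by increasing $y$, and coorients it towards the side to which $\partial_y$ points. Near $\Delta_i$ call the sign \emph{upper} if it orients $\alpha$ away from $\Delta_i$. Choose polar coordinates $(\theta,r)\in\rr/\zz\times[0,1]$ on $\Delta_i$ such that $2\pi\theta$ is the Euclidean angle on the boundary, $\alpha$ ends at $\theta=0$, and $\theta$ increases in the direction of the upper coorientation.

We extend $f$ over the discs to a homeomorphism $\psi$, by prescribing the first return map $(\theta,r)\mapsto(h_r(\theta),r)$ of $\Delta_i$. The map $h_1$ is given by $f$; we lift it to $\rr$ so that $|h_1(\theta)-\theta|<1/4$. For $1/2\le r\le1$ let $h_r$ interpolate linearly between $h_{1/2}(\theta)=\theta+1$ and $h_1$. For $r\le1/2$ put $h_r(\theta)=\theta+\rho(r)$.

Here $\rho$ is continuous, equals $2$ on $[0,1/4]$, and decreases from $2$ to $1$ on $[1/4,1/2]$. The decrease is strict, except that in $\Delta_1$ the function $\rho$ equals $1+1/q$ on one interval. We call the corresponding annulus the \emph{plateau}. Clearly $\psi$ is isotopic to $f$ relative to $P$.

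\subsubsection*{The arcs}
Let $\alpha_0$ be $\alpha$ prolonged radially in both discs down to $r=1/4$. For $1\le i\le d$ let $\alpha_i\subset\Delta_1$ be the radial arc $\theta=i\eta$ from the circle $r=1/2$ to the circle $\rho=1+1/k_i$. All these arcs cross the plateau. There $\psi^{lm}\alpha_i$ is the radial line $\ell(i,l)=\{\theta=i\eta+l/q\}$.

Next choose arcs $\beta_1,\beta_2,\beta_3$ in the interior of the plateau, each of which is the graph of a function $\theta(r)$. The three functions are defined on disjoint intervals and have finitely many turning points. We require that $\beta_t$ crosses $\ell(i,K-l)$ transversely exactly $\frac12(\Phi_l)_{it}$ times for $|l|\le L$, and meets no other line $\ell(\cdot,\cdot)$.

This is possible because the lines in question are consecutive and the required numbers are even and positive. Move forwards, zigzagging across each line an odd number of times, and then move straight back. Since $K>L$, all the arcs $\alpha_i,\beta_t$ are disjoint. Since the $\beta_t$ are graphs, any two of their images under powers of $\psi$ are disjoint or equal.

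\subsubsection*{The double cover}
At each end of each arc place a short \emph{cut}, starting at that end and running along the circle $r=\mathrm{const}$. At each turning point of each $\beta_t$ place a short cut along the circle $r=\mathrm{const}$, crossing $\beta_t$. The first return maps rotate all these circles with finite order, so the cuts have finite $\psi$-orbits. From now on all their images are also called cuts.

Iterates of the arcs meet each of these circles in finitely many points. The angles $i\eta$ are distinct modulo $1/q$ and modulo each $1/k_{i'}$. So if the cuts are short enough, they are disjoint, and an iterate of an arc meets them only at its own ends and turning points. Let $Q$ consist of $P$ and the ends of all cuts.

Let $\fal S\to S$ be the following double cover, branched over a subset of $Q$. Outside the discs its sheets are the two signs of $dy$. Over each disc they continue as two sheets, which are interchanged across every cut. Let $\fal\psi$ be the lift of $\psi$ which preserves the sign of $dy$. Since $p_1$ and $p_2$ are straight, the first return maps of $\fal\psi$ preserve the upper sheets over $\Delta_1$ and $\Delta_2$.

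The preimage $\fal a$ of each of our arcs $a$ is a two-sided simple closed curve. We orient and coorient it as follows. Outside the discs, use the sign of $dy$ as above. On the upper sheets:
\begin{itemize}
\item $\alpha_i$ is oriented by increasing $r$ and cooriented by increasing $\theta$;
\item $\beta_t$ is oriented by increasing $\theta$ and cooriented by increasing $r$.
\end{itemize}
On the lower sheets both directions are reversed. These choices fit together at a turning point of $\beta_t$, where both directions reverse and the sheet changes. They also fit together at the ends, because the covering involution reverses both directions of an annular neighbourhood of $\fal a$.

\subsubsection*{The map $\varphi$}
Let $c_a$ be the boundary of a thin neighbourhood of the arc $a$. Its preimage consists of two circles parallel to $\fal a$, which we frame like $\fal a$. Let $\cC$ be the family of all these framed circles on $\fal S$, punctured at the preimage of $Q$. The map
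\[\fal\varphi=\Big(\prod_{c\in\cC}t_c^n\Big)\fal\psi\]
is a lift of $\varphi=(\prod_at_{c_a}^n)\psi$, for suitable directions of the twists $t_{c_a}$. Each $c_a$ bounds a disc disjoint from $P$, so $\varphi$ is isotopic to $f$ relative to $P$.

\subsection{Intersection numbers}
\begin{lem}\label{lem:coh}
The family $\cC$ is coherent for $\fal\psi$. If $\psi^ja\ne b$ and $j\ge1$, then $\gen{\fal\psi^j\fal a,\fal b}$ is twice the number of interior crossings of the arcs $\psi^ja$ and $b$, plus the number of their common ends.
\end{lem}
\begin{proof}
We check that $\fal b$ crosses $\fal\psi^j\fal a$ positively wherever they meet. The two sheets give the same sign, so it is enough to look at one.

Outside the discs only $a=b=\alpha_0$ matters. At a crossing let $s_0$ and $s_j$ be the slopes of $\alpha$ and $f^j\alpha$, so that $|s_j|<|s_0|$. The coorientation of $f^j\alpha$ is given by $dy-s_jdx$. Its value on the tangent vector $(1/s_0,1)$ of $\alpha$ is positive.

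In $\Delta_1$ or $\Delta_2$ a meeting is possible only after some number $l$ of returns. The image of $\alpha_i$ is then the graph $\theta=h_r^l(i\eta)$, cooriented by increasing $\theta$. The function $r\mapsto h_r^l(i\eta)$ is strictly decreasing, except that it is constant on the plateau. So each meeting with $\alpha_{i'}$ is a positive crossing, which takes place at a point or along a segment of the plateau. At a common end, both arcs lie on the same side of the cut. Taking a square root preserves their angular order, so we get one crossing in $\fal S$, again positive.

Crossings between an iterate of $\alpha_i$ and an iterate of $\beta_t$ are positive in both orders, by the choice of framings.

Parallel copies of $\fal\psi^j\fal a$ and $\fal b$ can be drawn so that they meet once for each of these crossings. If $\psi^ja=b$, they can be drawn disjoint. Coherence follows.
\end{proof}

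Let $\Omega_j$ be the matrix $(\gen{\fal\psi^j\fal\alpha_i,\fal\alpha_{i'}})_{0\le i,i'\le d}$, and put
\[A(z)=\sum_{j\ge1}\Omega_jz^j.\]

\begin{lem}\label{lem:D}
The series $A(z)$ does not depend on $K$ or $\Phi$, and it converges at $1/\lambda$. The matrix $D=\frac1\nu\mathrm{Id}-A(1/\lambda)$ has entries in $\qq(\Lambda)$ and satisfies the assumptions of Lemma \ref{lem:eq}.
\end{lem}
\begin{proof}
The number of meetings of $\psi^{lm}\alpha_i$ with $\alpha_{i'}$ in $\Delta_1$ is determined by the values of $h_r^l(i\eta)-i'\eta$ at the ends of their common interval of radii. For $i=i'$ these values do not depend on $K$. For $i\ne i'$ they are
\[l+(i-i')\eta\quad\text{and}\quad l+l/k+(i-i')\eta,\]
where $k$ is one of $k_i,k_{i'}$. As $0<|(i-i')\eta|<1/k$, the number of integers between them does not depend on $K$ either. This proves the first claim.

The function $h_r^l(i\eta)$ varies by at most $9l/4$. So $l$ returns to a disc contribute at most $7l$ to an entry of the corresponding $\Omega_j$. The contribution from outside the discs is $2n_j$, and it occurs only for $i=i'=0$. By \eqref{eq:s1} and \eqref{eq:s2}, the row sums of $A(1/\lambda)$ are less than $1/\nu$. This gives (a), with $v_0=(1,\dots,1)^T$.

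For all $j\in\zz$, the entries of $\Omega_j$ are matrix coefficients of the $j$th power of an automorphism of $H^1(\fal S;\zz)$. Hence $A$ is a rational function over $\qq$, and $D$ has entries in $\qq(\lambda)=\qq(\Lambda)$. It also follows that, as rational functions,
\[A(1/z)=-\sum_{j\ge0}\Omega_{-j}z^j.\]

Suppose that $1/\Lambda$ is a conjugate of $\Lambda$. Then $\fal S$ is orientable, and the automorphism $\Lambda\mapsto1/\Lambda$ sends $\lambda$ to $\varepsilon/\lambda$. The framings of all the $\fal\alpha_i$ induce the same orientation of $\fal S$, and $\fal\psi$ multiplies it by $\varepsilon$. Skew-symmetry of the intersection form gives $\Omega_{-j}=-\varepsilon^j\Omega_j^T$. Also $\Omega_0=0$. Therefore $A(\varepsilon/z)=A(z)^T$, which proves (b).

Finally let $1\le i\le d$. The arcs $\psi^{lm}\alpha_i$ and $\alpha_i$ have $\lceil l/k_i\rceil-1$ interior crossings. They always share the outer end, and they share the inner end exactly when $k_i$ divides $l$. By Lemma \ref{lem:coh},
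\[A(z)_{ii}=\sum_{l\ge1}\big(\lceil l/k_i\rceil+\lfloor l/k_i\rfloor\big)z^{lm}=\Gamma_{k_i}(z^m).\]
So (c) follows from \eqref{eq:circ}.
\end{proof}

\subsection{Proof of Theorem \ref{tw:main}}
Apply Lemma \ref{lem:eq} to $D$, and use the resulting $\Phi$ and a large $K$ in the construction. By Lemma \ref{lem:coh} and the choice of the $\beta_t$,
\[\sum_{j\ge1}\gen{\fal\psi^j\fal\alpha_i,\fal\beta_t}\lambda^{-j}=\sum_{|l|\le L}(\Phi_l)_{it}\frac{\Lambda^{-(K-l)}}{1-\Lambda^{-2K}}=\frac{\Phi(\Lambda)_{it}}\kappa.\]
In the same way the sum with $\fal\alpha_i$ and $\fal\beta_t$ interchanged equals $\Phi(\Lambda^{-1})_{it}/\kappa$. Each arc gives two circles of $\cC$. Hence the matrix $G$ of the family $\cC$ satisfies
\[G(1/\lambda)=\begin{pmatrix}A(1/\lambda)&\Phi(\Lambda)/\kappa\\ \Phi(\Lambda^{-1})^T/\kappa&0\end{pmatrix}\otimes\begin{pmatrix}1&1\\1&1\end{pmatrix}.\]
This matrix is irreducible. Since $\nu=2n$, the equations \eqref{eq:sys} say exactly that $nG(1/\lambda)$ fixes the positive vector $(v,w)\otimes(1,1)$.

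So Proposition \ref{prop:coh} applies to $\fal\varphi$. Geodesics lift to geodesics, and therefore its conclusions descend to $S\setminus Q$. That is, the numbers $I(\varphi^tc_a,c_b)$ have growth rate $\lambda$, and every $\varphi$-invariant multicurve is disjoint from all the $c_a$.

Let $\gamma$ be a maximal $\varphi$-invariant multicurve, or the empty set if there is none. Being disjoint from the $c_a$, it is also $\psi$-invariant. Outside the inserted discs $\psi$ is pseudo-Anosov, so $\gamma$ can be isotoped into these discs. Let $Y$ be the component of $S\setminus\gamma$ which contains their complement. It is invariant under $\varphi$ and $\psi$, and $S\setminus Y$ is a union of discs disjoint from $P$.

The circle $c_{\alpha_0}$ encloses punctures from two different inserted discs, so it lies in $Y$. Each $c_{\beta_t}$ crosses a $\psi$-iterate of $c_{\alpha_0}$, and each $c_{\alpha_i}$ crosses a $\psi$-iterate of $c_{\beta_1}$. So all the $c_a$ lie in $Y$. By maximality of $\gamma$, the restriction of $\varphi$ to $Y$ is periodic or pseudo-Anosov. The growth rate shows that it is pseudo-Anosov with stretch factor $\lambda$. Collapsing each disc of $S\setminus Y$ to a puncture gives the required map.\qed

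\begin{wn}
A number $\lambda>1$ is the stretch factor of a pseudo-Anosov braid if and only if it is an algebraic unit whose conjugates other than $\lambda^{\pm1}$ lie in $\mathbb{A}_\lambda$.
\end{wn}
\begin{proof}
Apply Theorem \ref{tw:main} to the identity of the sphere with one puncture.
\end{proof}

\begin{uw}
Forgetting punctures does not increase the stretch factor. So for pseudo-Anosov $f$ the only value not covered by Theorem \ref{tw:main} is $\lambda(f)$ itself. We have not treated nontrivial periodic or reducible classes $f$, and we give no estimate of $|Q|$.
\end{uw}

\section{Surfaces of large complexity}
\begin{tw}\label{tw:all}
Let $\lambda>1$.
\begin{enumerate}
\item If $\lambda$ is an algebraic unit whose other conjugates lie in $\mathbb{A}_\lambda$, then it is a stretch factor on $N_g^s$ for all but finitely many pairs $(g,s)$. Otherwise it is a stretch factor on no $N_g^s$.
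\item If $\lambda$ is an algebraic unit whose conjugates other than $\lambda^{\pm1}$ lie in $\mathbb{A}_\lambda$, then it is the stretch factor of an orientation preserving map of $S_g^s$ for all but finitely many pairs $(g,s)$. Otherwise there is no such map on any $S_g^s$.
\end{enumerate}
\end{tw}
\begin{proof}
The negative statements follow from Proposition \ref{prop:nec}. For a fixed genus, Theorem \ref{tw:main} gives an example with some number of punctures. Adding a periodic orbit of any large period to the punctures gives examples for all large $s$. For large genus we use the following statement, in which the surfaces are nonorientable in case (1) and orientable in case (2).

\medskip\noindent\emph{Claim. For each $e\ge2$ there are $g(e)$ and $s(e)$ with the following property. Every closed surface of genus $g\ge g(e)$ has a pseudo-Anosov map with stretch factor $\lambda$, orientation preserving in case (2), which has at least $e$ fixed points and has invariant sets of every size $s\ge s(e)$.}

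\medskip
The Claim for $e=2$ covers large $g$ and all $s\ge s(2)$. The Claim for $e=\max(2,s(2))$ covers large $g$ and the remaining $s$. So it implies the theorem.

To prove the Claim, let $S$ be the projective plane in case (1) and the sphere in case (2). Let $|P|=e+1$, and let $\varphi$ be given by Theorem \ref{tw:main} for the identity of $(S,P)$. Its mapping torus is $W\cong S\times S^1$, and the points of $P$ are fixed points whose orbits in $W$ are homologous.

Let $p\in\{2,3\}$ and let $B\ne\emptyset$ be a finite invariant set. Suppose that the orbits of $B$ can be given nonzero coefficients in $\zz/p$ so that their sum vanishes in $H_1(W;\zz/p)$. By Poincar\'e--Lefschetz duality there is a cohomology class on the complement of these orbits, with coefficients in $\zz/p$ twisted by the orientation character, which is nonzero on every meridian. It defines an action of the fundamental group on $\zz/p$ by maps $x\mapsto\pm x+c$, in which the meridians act by nontrivial translations.

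Hence $\varphi$ lifts to a connected $p$-sheeted cover of $S$, totally branched over $B$, with Euler characteristic
\[p\chi(S)-(p-1)|B|.\]
If $B$ contains all one-pronged singularities, the lift is a pseudo-Anosov map of the closed surface with stretch factor $\lambda$. In case (2) it preserves orientation. In case (1) the cover is nonorientable, because it does not factor through the orientation cover.

Let $p=2$. The singularities with an odd number of prongs give a null-homologous cycle, since the double cover orienting one of the foliations extends over $W$. Add to them the remaining points of $P$, omitting one if their number is odd. Then add two homologous orbits of period $m$, which exist for all large $m$. In this way $|B|$ takes every large even value. We obtain all large genera in case (2), and all large even genera in case (1).

Let $p=3$, in case (1). Now $H_1(W;\zz/3)=\zz/3$, and the class of an orbit is its period. Take $P$, the one-pronged singularities, and one more orbit which makes the total number of points divisible by $3$, all with coefficient $1$. Add two orbits of period $m$ with coefficients $1$ and $-1$, and an orbit of period $3m'$. For large $m,m'$ the sums $2m+3m'$ take every large value, so the same is true of $|B|$. We obtain all large odd genera $2|B|-1$.

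In each case $B$ contains at least $e$ points of $P$, and their preimages are fixed points. The set $B$ consists of a fixed finite set and at most three further orbits. So for all $m''$ above a bound independent of $B$, there is an orbit of period $m''$ outside $B$. Its preimage, together with at most two fixed points, gives invariant sets of sizes $pm''$, $pm''+1$ and $pm''+2$. This proves the Claim.
\end{proof}

\begin{uw}
The finite set of exceptions must depend on $\lambda$, since the degree of a stretch factor on a given surface is bounded \cite{Thu}.
\end{uw}

\end{document}
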